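\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{properties}[theorem]{Properties}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Imm}{Im}

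\begin{document}

\title{Eigenvalue multiplicities and the rigidity of the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The distinct Laplace eigenvalues of the round two-sphere have multiplicities $1,3,5,\ldots$ Yau asked whether this sequence of integers characterizes the metrics of constant curvature. The answer was known to be positive for surfaces of revolution.

We prove that it is positive for all the metrics in a neighborhood of the round metric, with no symmetry assumption. More precisely, a perturbation of size $\eps$ which is bounded in a fixed Sobolev space splits one of the first $\eps^{-3/4}$ multiple eigenvalues, by a relative amount larger than $\eps^3$ (Section~4). The proof rests on a trace formula which identifies the second order variation of the first positive eigenvalue with the squared norm of a section of a nontrivial line bundle over the sphere (Section~3).

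We also give a positive answer, with no smallness assumption, for the metrics of area $4\pi$ and diameter at least $\pi$, and for those which have an orientation preserving isometry of even order (Section~5). The question remains open for arbitrary metrics.
\end{abstract}

\maketitle

\section{Introduction and Survey of Previous Results}

\subsection{Introduction}

Let $g$ be a smooth Riemannian metric on the sphere $\bS^2$, with Laplace-Beltrami operator $\Delta_g$. The eigenvalues of $-\Delta_g$ are repeated according to their multiplicities, and their labels \emph{start from} $1$,
\[
0=\lambda_1<\lambda_2\le\lambda_3\le\cdots .
\]
We write $\mult(\lambda_j)$ for the multiplicity of $\lambda_j$, and $g_0$ for the round metric of the unit sphere of $\R^3$. We say that $g$ has \emph{round multiplicities} if, as is the case for $g_0$,
\begin{equation}\label{E-round}
\lambda_{k^2+1}=\cdots=\lambda_{(k+1)^2}<\lambda_{(k+1)^2+1}\quad\text{for all } k\ge0 .
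\end{equation}
This condition says nothing about the values of the eigenvalues. Yau \cite[Problem~41]{Yau} asked whether it forces $g$ to have constant curvature. Our main result solves the local form of this problem.

\begin{theorem}\label{T-local}
There is a neighborhood of $g_0$ in the $C^{62}$ topology in which every smooth metric with round multiplicities has constant curvature.
\end{theorem}

Up to a diffeomorphism and a scaling, any metric can be written as $(1+\rho)g_0$, with $\rho$ orthogonal to the spherical harmonics of degrees $0$ and $1$. For $k\ge1$, we measure the splitting of the $k$th positive eigenvalue of $g_0$ by
\[
\omega_k(\rho):=\frac{\lambda_{(k+1)^2}}{\lambda_{k^2+1}}-1 ,
\]
where the eigenvalues are those of $(1+\rho)g_0$. Theorem~\ref{T-local} follows from a quantitative statement.

\begin{theorem}\label{T-split}
For every $B>0$ there exists $\eps_0>0$ with the following property. Let $\rho$ be a real function on $\bS^2$, orthogonal to the spherical harmonics of degrees $0$ and $1$. Assume that $\|\rho\|_{H^{61}}\le B$, and that $\eps:=\|\rho\|_{L^2}$ satisfies $0<\eps\le\eps_0$. Then
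\[
\omega_k(\rho)>\eps^3\quad\text{for some } k \text{ with } 1\le k\le\eps^{-3/4}.
\]
\end{theorem}

The next two results involve no smallness assumption.

\begin{theorem}\label{T-diam}
A smooth metric on $\bS^2$ with round multiplicities, area $4\pi$, and diameter at least $\pi$, has constant curvature.
\end{theorem}

\begin{corollary}\label{C-inv}
A smooth metric on $\bS^2$ with round multiplicities, which has an orientation preserving isometry of even order, has constant curvature.
\end{corollary}

\begin{remarks}\leavevmode
\begin{enumerate}
\item Theorem~\ref{T-local} cannot be obtained by linearization. When $\rho$ is odd under the antipodal map, no eigenvalue splits to first order. Nor does it follow from the periodicity of the geodesic flow: by Guillemin's theorem \cite{Gui}, every odd function is tangent to a deformation of $g_0$ through Zoll metrics, that is, metrics all of whose geodesics are closed.
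\item We have made no attempt to optimize the exponents in Theorems~\ref{T-local} and~\ref{T-split}.
\item We do not solve Yau's problem in full. What is left is described in Section~\ref{S-final}.
\end{enumerate}
\end{remarks}

Section~\ref{S-prereq} collects the notation and a perturbation lemma. Section~\ref{S-trace} contains the two trace formulas. Theorems~\ref{T-local} and~\ref{T-split} are proved in Section~\ref{S-local}. Theorem~\ref{T-diam} and its corollary are proved in Section~\ref{S-diam}, which can be read independently.

\subsection{Survey of previous results}

Most of the work on multiplicities in dimension two deals with one eigenvalue at a time. On the sphere, Cheng \cite{Che} proved that $\mult(\lambda_2)\le3$. Besson \cite{Bes} and Nadirashvili \cite{Nad} obtained $\mult(\lambda_j)\le2j-1$. For $j\ge3$, M.~and T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHN} lowered this bound to $2j-3$. The monograph of B\'erard and Helffer \cite{BH}, which was our starting point, gives a complete proof of that estimate. Recently, Chen, Long and Zhang \cite{CLZ} proved that $\mult(\lambda_j)\le j$ for $j\ge3$, and that this is sharp among Schr\"odinger operators.

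The round metric attains these upper bounds for $\lambda_2$ and $\lambda_5$ only, and equality does not single it out. Indeed, the multiplicities $1,3,5$ persist under all small perturbations with icosahedral symmetry. Any rigidity must therefore come from the interplay between different eigenvalues.

The main reference on Yau's problem is Zelditch's paper \cite{Zel}. He proved that a metric with round multiplicities is a Zoll metric with a single distinct eigenvalue in each spectral cluster, and he computed the first obstruction to this property in terms of curvature and Jacobi fields. He also settled the analogous question on real projective spaces. For surfaces of revolution, a positive answer is given in \cite{Eng1,Zel}; this case is contained in Corollary~\ref{C-inv}. To our knowledge, it was not known whether the round metric could be deformed nontrivially while keeping all its multiplicities.

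Our proofs combine the following ingredients.
\begin{enumerate}[(i)]
\item The Green function of a Fourier mode on a cylinder is constant on the diagonal (Lemma~\ref{L-linear}). This fact underlies Engman's trace formulas for surfaces of revolution \cite{Eng2}. We apply it around every axis, to metrics with no symmetry.
\item A trace formula for the second order terms of perturbation theory, summed over all the eigenvalues (Proposition~\ref{P-quad}). This is the main new point.
\item A topological obstruction of Poincar\'e-Hopf type (Properties~\ref{P-Psi}). An obstruction of the same kind concludes the proof of the bound $2j-3$, see \cite{HHN} and \cite[Chapter~3]{BH}.
\item Interpolation between a weak and a strong norm, a common device in local rigidity theorems.
\item For Theorem~\ref{T-diam}, the determination of an entire function by its zeros and its growth. The model is Hochstadt's proof \cite{Hoc} of Borg's theorem \cite{Bor} on Hill operators whose gaps are all closed.
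\end{enumerate}

\section{Prerequisites on Spherical Harmonics and Perturbations}\label{S-prereq}

\subsection{Definitions, notation and preliminary results}

In Sections~\ref{S-prereq}--\ref{S-local}, integrals over $\bS^2$ refer to the area measure of $g_0$, and $\|\cdot\|$ is the $L^2$ norm or the operator norm on $L^2$. A function is identified with the operator of multiplication by this function. The letters $c,C$ stand for positive constants.

Let $\cH_k$ be the space of spherical harmonics of degree $k$, with eigenvalue $\Lambda_k:=k(k+1)$. The orthogonal projection $\Pi_k$ onto $\cH_k$ has kernel $\frac{2k+1}{4\pi}P_k(x\cdot y)$, where $P_k$ is the Legendre polynomial. We set $f_\ell:=\Pi_\ell f$, and
\[
S_k:=\sum_{\ell\ne k}\frac{\Pi_\ell}{\Lambda_\ell-\Lambda_k},\qquad\text{so that } \|S_k\|=\frac1{2k}\text{ for } k\ge1 .
\]
We call $f$ a \emph{polynomial of degree at most} $L$, where $L\ge1$, if $f_\ell=0$ for $\ell>L$. Such a function satisfies
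\begin{equation}\label{E-bern}
\|f\|_\infty\le CL\|f\|,\qquad \|f\|_{C^1}\le CL^2\|f\| .
\end{equation}
For any $f$, the bound $\|f_\ell\|_\infty\le C(\ell+1)^{1/2}\|f_\ell\|$ gives
\begin{equation}\label{E-tail}
\Big\|\sum_{\ell>L}f_\ell\Big\|_\infty\le CL^{-60}\|f\|_{H^{61}} .
\end{equation}
The words \emph{even} and \emph{odd} refer to the antipodal map.

Let $a_j:=4^{-j}\binom{2j}{j}$. This sequence is decreasing, and comparable to $(j+1)^{-1/2}$. We use the following classical formulas \cite[Chapter~XV]{WW}:
\begin{align}
P_\ell(\cos\theta)&=\sum_{j=0}^{\ell}a_j\,a_{\ell-j}\,e^{i(\ell-2j)\theta},\label{E-leg1}\\
\int_{-1}^1P_k^2\,P_\ell\,dt&=\frac{2}{2k+\ell+1}\,\frac{a_{\ell/2}^2\,a_{k-\ell/2}}{a_{k+\ell/2}}\qquad(\ell\text{ even},\ \ell\le2k).\label{E-leg2}
\end{align}
For odd $\ell$, let $I_\ell:=\int_{-1}^1P_\ell(t)\,\frac{dt}{t}$. Then $I_1=2$, and the three term recurrence gives $(\ell+2)I_{\ell+2}=-(\ell+1)I_\ell$. Hence
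\begin{equation}\label{E-leg3}
c\,\ell^{-1/2}\le|I_\ell|=\frac{2}{\ell\,a_{(\ell-1)/2}}\le2 .
\end{equation}
Finally, let $j_\ell$ be the spherical Bessel function. For $v\in\cH_\ell$, $\xi\in\bS^2$ and $\ell\ne k$,
\begin{equation}\label{E-bessel}
\int e^{it\,\xi\cdot x}v(x)\,dx=4\pi i^\ell j_\ell(t)\,v(\xi),\qquad
\int_0^\infty j_\ell\,j_k\,dt=\frac{\sin\frac{\pi(\ell-k)}2}{\Lambda_\ell-\Lambda_k}.
\end{equation}
The second formula is a case of the Weber-Schafheitlin integral \cite[\S13.41]{Wat}.

\subsection{Second order perturbation of a multiple eigenvalue}

The eigenvalue problem for the metric $(1+\rho)g_0$ reads $-\Delta_{g_0}u=\lambda(1+\rho)u$. For $k\ge1$, define the number $\delta_k(\rho)$ and the operator $M_k(\rho)$ by
\[
\delta_k(\rho):=\frac1{\lambda_{k^2+1}}-\frac1{\Lambda_k},\qquad
M_k(\rho):=\frac1{\Lambda_k}\,\Pi_k\rho\,\Pi_k+\Pi_k\rho\,S_k\,\rho\,\Pi_k .
\]

\begin{lemma}\label{L-pert}
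There exist absolute constants $c_0,C$ such that, if $k\ge1$ and $\eta:=\|\rho\|_\infty\le c_0/k$, then
\[
\|M_k(\rho)-\delta_k(\rho)\,\Pi_k\|\le C\big(\eta^3+\omega_k(\rho)\big).
\]
\end{lemma}

\begin{proof}
Let $\mu:=\lambda_{k^2+1}$. By the min-max principle, $|\mu-\Lambda_k|\le2\eta\Lambda_k$ and $\omega_k\le4\eta$. Let $E$ be the span of orthogonal eigenfunctions with labels $k^2+1,\ldots,(k+1)^2$. Any $u\in E$ satisfies
\begin{equation}\label{E-pert1}
(-\Delta_{g_0}-\Lambda_k)u=(\mu-\Lambda_k)u+\mu\rho u+r,\qquad\text{with } \|r\|\le Ck^2\omega_k\|u\| .
\end{equation}
Write $u=u_0+u_1$, with $u_0=\Pi_ku$. Applying $S_k$ to \eqref{E-pert1}, we find that $\|u_1\|\le Ck\eta\|u\|$. For $c_0$ small enough, it follows that $\|u\|\le2\|u_0\|$. The map $\Pi_k:E\to\cH_k$ is then injective, hence bijective. The same equation gives
\[
u_1-\Lambda_kS_k\rho u_0=S_k\big((\mu-\Lambda_k)(u_1+\rho u_0)+\mu\rho u_1+r\big),
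\]
and the right hand side has norm at most $C(k^2\eta^2+k\omega_k)\|u_0\|$. Now apply $\Pi_k$ to \eqref{E-pert1}, and divide by $\mu\Lambda_k$:
\[
\delta_ku_0=\frac1{\Lambda_k}\Pi_k\rho\,(u_0+u_1)+\frac{\Pi_kr}{\mu\Lambda_k}.
\]
Inserting the estimate for $u_1$, we obtain $\|\delta_ku_0-M_ku_0\|\le C(\eta^3+\omega_k)\|u_0\|$.
\end{proof}

\section{Two Trace Formulas}\label{S-trace}

\subsection{Preamble}

Let $(r,\theta)$ be the colatitude and the longitude on $\bS^2$. Let $R_\alpha$ be the rotation $\theta\mapsto\theta+\alpha$, and $T_\alpha u:=u\circ R_\alpha$. We shall pair the operators $M_k$ with
\[
A:=\frac1{2\pi}\int_0^{2\pi}w(\alpha)\,T_\alpha\,d\alpha,\qquad w(\alpha):=\cos\alpha-\cos2\alpha .
\]
Let $Y_k^m$, $|m|\le k$, be the usual orthonormal spherical harmonics. The operator $A$ multiplies $Y_k^m$ by $\frac12$ if $|m|=1$, by $-\frac12$ if $|m|=2$, and by $0$ otherwise. Therefore, for any bounded operator $X$,
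\begin{equation}\label{E-A}
\Tr(A\Pi_1)=1,\qquad\Tr(A\Pi_k)=0\ \text{ for } k\ne1,\qquad|\Tr(A\Pi_kX\Pi_k)|\le2\|X\| .
\end{equation}
Throughout this section, $0<h\le\frac12$ and $s:=1-h$. We compute the Abel sums $\sum_ks^k\Tr(AM_k)$, treating the two terms of $M_k$ separately.

\subsection{The linear term}

\begin{lemma}\label{L-linear}
If $p$ is bounded and $\int p=0$, then
\[
\Big|\sum_{k\ge1}\frac{s^k}{\Lambda_k}\Tr(A\Pi_k\,p\,\Pi_k)\Big|\le Ch^{1/2}\|p\|_\infty .
\]
\end{lemma}

\begin{proof}
Fix $m\ge1$. In the Mercator coordinate $t$, write $Y_k^m=y_k(t)e^{im\theta}$, so that
\[
-y_k''+m^2y_k=\Lambda_k\,(\cosh t)^{-2}\,y_k .
\]
The functions $(2\pi/\Lambda_k)^{1/2}y_k$, $k\ge m$, form an orthonormal basis of $H^1(\R)$ for the squared norm $\int(y'^2+m^2y^2)\,dt$. The reproducing kernel of this space is $e^{-m|t-t'|}/(2m)$. It follows that, away from the poles,
\[
\sum_{k\ge m}\frac{|Y_k^m|^2}{\Lambda_k}=\frac1{4\pi m}.
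\]
We have $\Tr(A\Pi_kp\Pi_k)=\int p\,(|Y_k^1|^2-|Y_k^2|^2)$, with $Y_1^2:=0$. For $s=1$, the sum in the lemma is therefore equal to $\frac1{8\pi}\int p=0$. To conclude, use \eqref{E-A} and the inequality $1-s^k\le(kh)^{1/2}$.
\end{proof}

\subsection{The quadratic term}

Let $f$ be a real odd polynomial of degree at most $L$. Integrate it along the meridians, and expand the result in a Fourier series,
\[
\psi(\theta):=\int_0^\pi f(r,\theta)\,dr=\sum_j\psi_j(f)\,e^{ij\theta}.
\]
Since $f$ is odd, $\psi(\theta+\pi)=-\psi(\theta)$, and only odd $j$ occur.

\begin{proposition}\label{P-quad}
With the above notation,
\[
\Big|\sum_{k\ge1}s^k\Tr(A\Pi_kfS_kf\Pi_k)-\frac14|\psi_3(f)|^2\Big|\le Ch^{1/2}L^4\|f\|^2 .
\]
\end{proposition}

The proof relies on the fact that a single kernel represents all the operators $S_kf\Pi_k$. For $z\in\R^3\setminus\{0\}$, let $\sigma_z$ be the reflection in the plane $z^\perp$, and define
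\begin{equation}\label{E-beta}
\beta(z):=\frac1{32\pi^2}\int_{\bS^2}\frac{f(\xi)-f(\sigma_z\xi)}{\xi\cdot z}\,d\xi .
\end{equation}
The integrand is bounded, and $\beta$ is positively homogeneous of degree $-1$.

\begin{lemma}\label{L-beta}
The function $\beta$ has the following properties.
\begin{enumerate}[(i)]
\item On $\bS^2$, $\beta=\frac1{8\pi}\sum_\ell I_\ell f_\ell$.
\item For any $k\ge0$ and $u\in\cH_k$, $\ S_k(fu)(x)=\int_{\bS^2}\beta(x-y)\,u(y)\,dy$.
\item Let $n(\theta):=(-\sin\theta,\cos\theta,0)$. Then $\beta(n(\theta))=\frac{i}{8\pi}\sum_j\sgn(j)\,\psi_j\,e^{ij\theta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau>0$, let
\[
\beta_\tau(z):=\frac1{16\pi^2}\int f(\xi)\,\frac{\xi\cdot z}{(\xi\cdot z)^2+\tau^2}\,d\xi
=\frac1{16\pi^2}\int f(\xi)\int_0^\infty e^{-\tau t}\sin(t\,\xi\cdot z)\,dt\,d\xi .
\]
Symmetrizing the first integral under $\sigma_z$, we see that $|\beta_\tau(z)|\le C\|f\|_{C^1}/|z|$, and that $\beta_\tau\to\beta$ pointwise as $\tau\to0$.

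\emph{Assertion (i).} Apply the Funk-Hecke formula to $\beta_\tau$, and let $\tau\to0$.

\emph{Assertion (ii).} We may assume that $u$ is real. Let $v\in\cH_\ell$ be real. By the first formula in \eqref{E-bessel},
\[
\iint\beta_\tau(x-y)\,v(x)\,u(y)\,dx\,dy=\sin\tfrac{\pi(\ell-k)}2\,\Big(\int fuv\Big)\int_0^\infty e^{-\tau t}j_\ell\,j_k\,dt .
\]
Let $\tau\to0$, using dominated convergence on both sides. If $\ell-k$ is odd, the second formula in \eqref{E-bessel} shows that the limit is $(\Lambda_\ell-\Lambda_k)^{-1}\int fuv$. If $\ell-k$ is even, the limit is $0$, and $\int fuv=0$ by parity. In both cases, the limit is $\int vS_k(fu)$.

\emph{Assertion (iii).} If $\xi$ has coordinates $(r,\theta+t)$, then $\xi\cdot n(\theta)=\sin r\sin t$, and $\sigma_{n(\theta)}\xi$ has coordinates $(r,\theta-t)$. The factor $\sin r$ cancels with that of the area element, and
\[
\beta(n(\theta))=\frac1{32\pi^2}\int_0^{2\pi}\frac{\psi(\theta+t)-\psi(\theta-t)}{\sin t}\,dt .
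\]
For odd $j$, we have $\int_0^{2\pi}\frac{\sin jt}{\sin t}\,dt=2\pi\sgn(j)$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P-quad}]
Let $F(x,y):=f(y)\,\beta(y-x)$. We proceed in three steps.

\smallskip\noindent\textbf{(A)} \emph{The sum as an integral.} By Lemma~\ref{L-beta}\,(ii),
\[
\Tr(T_\alpha\Pi_kfS_kf\Pi_k)=\iint\Pi_k(R_\alpha x,y)\,F(x,y)\,dy\,dx .
\]
The series $\sum_{k\ge0}s^k\Pi_k(x,y)$ converges uniformly to the Poisson kernel
\[
\cP(x,y)=\frac{1-s^2}{4\pi\,(h^2+s|x-y|^2)^{3/2}}\le\frac{Ch^{1/2}}{|x-y|^{5/2}},
\]
whose integral in $y$ is $1$. Since $A\Pi_0=0$, the sum in the proposition is equal to
\begin{equation}\label{E-sumint}
\frac1{2\pi}\int_0^{2\pi}w(\alpha)\iint\cP(R_\alpha x,y)\,F(x,y)\,dy\,dx\,d\alpha .
\end{equation}

\smallskip\noindent\textbf{(B)} \emph{Removing the Poisson kernel.} Let $\Theta:=L^4\|f\|^2$. By \eqref{E-bern}, \eqref{E-leg3} and Lemma~\ref{L-beta}\,(i), we have $\|f\|_{C^1}\|\beta\|_{C^1(\bS^2)}\le C\Theta$. Fix two distinct points $x,x'\in\bS^2$, and set $d:=|x-x'|$. By homogeneity,
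\[
|F(x,y)-F(x,x')|\le
\begin{cases}
C\Theta\,|y-x'|\,d^{-2}&\text{if } |y-x'|\le d/2,\\
C\Theta\,\big(|y-x|^{-1}+d^{-1}\big)&\text{otherwise.}
\end{cases}
\]
Multiply by $|y-x'|^{-5/2}$ and integrate in $y$. The first region contributes at most $C\Theta d^{-3/2}$. So does the second one, as one sees by treating the sets $|y-x|<d$ and $|y-x|\ge d$ separately. Hence
\[
\Big|\int\cP(x',y)F(x,y)\,dy-F(x,x')\Big|\le C\Theta h^{1/2}d^{-3/2}.
\]
For $x'=R_\alpha x$ and $0<\alpha<2\pi$, we have $d=2\sin\frac\alpha2\,\sin r$. Since $|w(\alpha)|\le C\sin^2\frac\alpha2$, the function $w(\alpha)\,d^{-3/2}$ is integrable in $(\alpha,x)$. Up to an error at most $C\Theta h^{1/2}$, the integral \eqref{E-sumint} is therefore equal to
\begin{equation}\label{E-limit}
\frac1{2\pi}\int_0^{2\pi}w(\alpha)\int F(x,R_\alpha x)\,dx\,d\alpha .
\end{equation}

\smallskip\noindent\textbf{(C)} \emph{Computing the limit.} We have $R_\alpha x-x=2\sin\frac\alpha2\,\sin r\;n(\theta+\frac\alpha2)$. By the homogeneity of $\beta$, the factor $\sin r$ cancels once more. Using Lemma~\ref{L-beta}\,(iii), we obtain
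\begin{equation}\label{E-char}
\begin{split}
\int F(x,R_\alpha x)\,dx&=\frac1{2\sin\frac\alpha2}\int_0^{2\pi}\psi(\theta+\alpha)\,\beta\big(n(\theta+\tfrac\alpha2)\big)\,d\theta\\
&=\frac14\sum_{j>0}|\psi_j|^2\,\frac{\sin\frac{j\alpha}2}{\sin\frac\alpha2}
=\frac14\sum_{k\ge0}|\psi_{2k+1}|^2\,\Tr(T_\alpha\Pi_k).
\end{split}
\end{equation}
By \eqref{E-A}, the integral \eqref{E-limit} is equal to $\frac14|\psi_3|^2$.
\end{proof}

\subsection{Varying the axis}

For $Q\in SO(3)$, let $\Psi_f(Q):=\psi_3(f\circ Q)$.

\begin{properties}\label{P-Psi}
Let $f$ be a real odd polynomial of degree at most $L$.
\begin{enumerate}[(i)]
\item The function $\Psi_f$ vanishes at some point of $SO(3)$.
\item If $f_1=0$, then $\|f\|^2\le CL^2\max|\Psi_f|^2$.
\end{enumerate}
\end{properties}

\begin{proof}
\emph{Assertion (i).} The function $\Psi_f$ is continuous, and $\Psi_f(QR_\alpha)=e^{3i\alpha}\Psi_f(Q)$. If it had no zero, the map $\Psi_f/|\Psi_f|:SO(3)\to\bS^1$ would have degree $3$ on the loop $\alpha\mapsto R_\alpha$. This is impossible, because the fundamental group of $SO(3)$ is finite.

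\emph{Assertion (ii).} The function associated with $f\circ Q$ by \eqref{E-beta} is $\beta\circ Q$. By Lemma~\ref{L-beta}\,(iii),
\[
|\Psi_f(Q)|=\Big|\frac1{2\pi}\int_0^{2\pi}8\pi\,\beta(Qn(\theta))\,e^{-3i\theta}\,d\theta\Big| .
\]
Let $dQ$ be the Haar probability measure. For any real polynomial $v$, Schur's orthogonality relations give $\int v(Qx)v(Qy)\,dQ=\frac1{4\pi}\sum_\ell\|v_\ell\|^2P_\ell(x\cdot y)$. Take $v=8\pi\beta$, and use Lemma~\ref{L-beta}\,(i) and \eqref{E-leg1}:
\[
\int|\Psi_f|^2\,dQ=\frac1{4\pi}\sum_{\ell\ge3,\ \ell\text{ odd}}I_\ell^2\;a_{(\ell+3)/2}\,a_{(\ell-3)/2}\,\|f_\ell\|^2 .
\]
By \eqref{E-leg3}, the coefficient of $\|f_\ell\|^2$ is at least $c\,\ell^{-2}$.
\end{proof}

\section{Metrics Close to the Round Metric}\label{S-local}

\subsection{Introduction}

We prove Theorem~\ref{T-split} by contradiction. In this section the constants may depend on $B$, and $\eps$ is small in terms of $B$.

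\begin{assumptions}\label{A-main}
The real function $\rho$ satisfies $\rho_0=\rho_1=0$, $\|\rho\|_{H^{61}}\le B$ and $\eps=\|\rho\|>0$. Furthermore, $\omega_k(\rho)\le\eps^3$ for $1\le k\le\eps^{-3/4}$.
\end{assumptions}

Set $L:=\eps^{-1/20}$, so that $\eps=L^{-20}$ and $\eps^{-3/4}=L^{15}$. Write
\[
\sum_{\ell\le L}\rho_\ell=p+f,\qquad\text{with } p\text{ even and } f\text{ odd}.
\]
By \eqref{E-tail} and \eqref{E-bern},
\begin{equation}\label{E-trunc}
\|\rho-p-f\|_\infty\le C\eps^3,\qquad\|p\|_\infty+\|f\|_\infty\le CL\eps .
\end{equation}
The min-max principle then gives $\omega_k(p+f)\le C\eps^3$ for $1\le k\le L^{15}$. For these values of $k$, we have $k\|p+f\|_\infty\le CL^{-4}$, so that Lemma~\ref{L-pert} applies to $p+f$. By parity, $\Pi_kf\Pi_k$, $\Pi_kpS_kf\Pi_k$ and $\Pi_kfS_kp\Pi_k$ vanish. Letting $\delta_k:=\delta_k(p+f)$, we obtain, for $1\le k\le L^{15}$,
\begin{equation}\label{E-main}
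\Big\|\frac1{\Lambda_k}\Pi_kp\Pi_k+\Pi_kfS_kf\Pi_k+\Pi_kpS_kp\Pi_k-\delta_k\Pi_k\Big\|\le CL^3\eps^3 .
\end{equation}
We shall show that both $p$ and $f$ are much smaller than $\eps$.

\subsection{The even part}

\begin{claim}\label{C-even}
Under Assumptions~\ref{A-main}, $\|p\|\le CL^{7/2}\eps^2$ and $\|p\|_\infty\le CL^{9/2}\eps^2$.
\end{claim}

\begin{proof}
Take $k=\lceil L\rceil$. By \eqref{E-trunc} and \eqref{E-main},
\[
\|\Pi_kp\Pi_k-\Lambda_k\delta_k\Pi_k\|\le C\Lambda_k\big(k^{-1}L^2\eps^2+L^3\eps^3\big)\le CL^3\eps^2 .
\]
Since $\int p=0$, the operator $\Pi_kp\Pi_k$ has trace zero. Subtracting a multiple of $\Pi_k$ can only increase its Hilbert-Schmidt norm, and hence
\[
\|\Pi_kp\Pi_k\|_{HS}^2\le C(2k+1)L^6\eps^4\le CL^7\eps^4 .
\]
On the other hand, by the Funk-Hecke formula,
\[
\|\Pi_kp\Pi_k\|_{HS}^2=\iint\Pi_k(x,y)^2p(x)p(y)\,dx\,dy=\frac{(2k+1)^2}{8\pi}\sum_\ell\|p_\ell\|^2\int_{-1}^1P_k^2P_\ell\,dt .
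\]
For even $\ell\le L$, the last integral is at least $cL^{-2}$ by \eqref{E-leg2}. The right hand side is thus at least $c\|p\|^2$. This proves the first inequality, and \eqref{E-bern} gives the second one.
\end{proof}

\subsection{The odd part}

\begin{claim}\label{C-odd}
Under Assumptions~\ref{A-main}, $\|f\|^2\le CL^{-1/2}\eps^2$.
\end{claim}

\begin{proof}
By Claim~\ref{C-even}, $\|\Pi_kpS_kp\Pi_k\|\le CL^9\eps^4\le CL^3\eps^3$, and this term can be dropped from \eqref{E-main}. Fix $Q\in SO(3)$. The resulting inequality also holds for $p\circ Q$ and $f\circ Q$, with the \emph{same} numbers $\delta_k$. Define
\[
t_k:=\frac1{\Lambda_k}\Tr\big(A\Pi_k(p\circ Q)\Pi_k\big)+\Tr\big(A\Pi_k(f\circ Q)S_k(f\circ Q)\Pi_k\big).
\]
By \eqref{E-A},
\[
|t_1-\delta_1|\le CL^3\eps^3,\qquad|t_k|\le CL^3\eps^3\quad\text{for } 2\le k\le L^{15}.
\]
For all $k$, we also have the crude bound $|t_k|\le C(\|p\|_\infty+\|f\|_\infty^2)\le CL^{9/2}\eps^2$.

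Choose $h:=L^{-14}$ and $s=1-h$. Then $\sum_{k\ge1}s^k\le L^{14}$, and $\sum_{k>L^{15}}s^k\le L^{14}e^{-L}$. It follows that
\[
\Big|\sum_{k\ge1}s^kt_k-s\delta_1\Big|\le CL^{17}\eps^3+CL^{19}e^{-L}\eps^2\le CL^{-3}\eps^2 .
\]
We now evaluate the same sum with Lemma~\ref{L-linear} and Proposition~\ref{P-quad}. Since $h^{1/2}=L^{-7}$,
\[
\Big|\sum_{k\ge1}s^kt_k-\frac14|\Psi_f(Q)|^2\Big|\le CL^{-7}\big(L^{9/2}+L^4\big)\eps^2 .
\]
Comparing the two inequalities, we find that
\begin{equation}\label{E-key}
\Big|\,s\delta_1-\frac14|\Psi_f(Q)|^2\Big|\le CL^{-5/2}\eps^2\qquad\text{for all } Q\in SO(3).
\end{equation}
The number $s\delta_1$ does not depend on $Q$. Apply \eqref{E-key} at a zero of $\Psi_f$, which exists by Properties~\ref{P-Psi}\,(i). This gives $|s\delta_1|\le CL^{-5/2}\eps^2$. Applying \eqref{E-key} again, we obtain $\max|\Psi_f|^2\le CL^{-5/2}\eps^2$. Since $f_1=\rho_1=0$, the claim follows from Properties~\ref{P-Psi}\,(ii).
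\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T-split}]
Under Assumptions~\ref{A-main}, the estimate \eqref{E-trunc} and the two claims give
\[
\eps=\|\rho\|\le C\eps^3+CL^{7/2}\eps^2+CL^{-1/4}\eps\le C\eps^{1+1/80}.
\]
This is a contradiction when $\eps$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-local}]
The normalized solution of the Beltrami equation depends continuously, in $C^{m+1,1/2}$, on the coefficient in $C^{m,1/2}$, see \cite{ES}. A metric which is close to $g_0$ in $C^{62}$ is therefore isometric to a metric $g$ conformal to $g_0$, whose conformal factor is close to $1$ in $C^{61}$.

For $a\in\R^3$, let $\phi_a$ be the time one flow of the $g_0$-gradient of $x\mapsto a\cdot x$. This is a conformal map. When $g=g_0$, the map $a\mapsto\int x\,dv_{\phi_a^*g}$ vanishes at $a=0$, with differential $-\frac{8\pi}3\mathrm{Id}$. By the implicit function theorem, it has a zero $a$ close to $0$ when $g$ is close to $g_0$. After rescaling the area to $4\pi$, the metric $\phi_a^*g$ becomes $(1+\rho)g_0$, with $\rho_0=\rho_1=0$ and $\rho$ small in $H^{61}$.

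If the initial metric has round multiplicities, then $\omega_k(\rho)=0$ for all $k$. Theorem~\ref{T-split}, with $B=1$, implies that $\rho=0$.
\end{proof}

\section{Metrics with Diameter at least $\pi$}\label{S-diam}

\subsection{Preamble}

In this section, $g$ is a smooth metric with round multiplicities and area $4\pi$, and integrals refer to $g$. We denote the distinct eigenvalues by $0=\mu_0<\mu_1<\cdots$, and the kernels of the corresponding spectral projections by $\Pi_k^g$. We use two known results.

\begin{theorem}[Zelditch \cite{Zel}]\label{T-Z}
All the geodesics of $g$ are closed, with least period $2\pi$, and $\mu_k=k(k+1)+O(1)$.
\end{theorem}

The fact that the geodesics are closed, with one distinct eigenvalue in each high cluster, is proved in \cite{Zel}. The value of the period comes from \cite{GG,Wei1}. The position of the $k$th cluster, and the fact that it contains $2k+1$ eigenvalues for large $k$, come from \cite{Wei2,CdV}.

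\begin{theorem}[Hersch \cite{Her}]\label{T-H}
For any metric of area $4\pi$ on $\bS^2$, the first positive eigenvalue is at most $2$, with equality only if the curvature is constant.
\end{theorem}

To prove Theorem~\ref{T-diam}, it suffices to show that $\mu_1=2$. Let $x,y$ be two points at distance at least $\pi$. Choose a global conformal coordinate $z$ with $z(x)=0$ and $z(y)=\infty$, and let $\zeta:=1/z$. For $a\ge0$, define
\[
J_au:=\tfrac1{a!}\partial_z^au(x),\quad J_{-a}u:=\tfrac1{a!}\partial_{\bar z}^au(x),\quad
J'_au:=\tfrac1{a!}\partial_\zeta^au(y),\quad J'_{-a}u:=\tfrac1{a!}\partial_{\bar\zeta}^au(y).
\]
Let $G_\lambda$ be the kernel of $(-\Delta_g-\lambda)^{-1}$, which is smooth off the diagonal. For $|a|,|b|\le2$, set
\[
\cG_{ab}(\lambda):=(J_a\otimes J'_b)\,G_\lambda,\qquad
\cE_{ab}(\lambda):=\chi(\lambda)\,\cG_{ab}(\lambda),\qquad
\chi(\lambda):=\lambda\prod_{k\ge1}\Big(1-\frac\lambda{\mu_k}\Big).
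\]
The poles of $\cG_{ab}$ are simple, so that $\cE_{ab}$ is entire, and
\begin{equation}\label{E-res}
\cE_{ab}(\mu_k)=-\chi'(\mu_k)\,(J_a\otimes J'_b)\,\Pi^g_k .
\end{equation}
For $n=2,3,4$, let $D_n(\lambda)$ be the determinant of the matrix $(\cG_{ab})$, with $a$ and $b$ running over $\{0,1\}$, $\{-1,0,1\}$ and $\{-1,0,1,2\}$ respectively. We compute $D_2D_4/D_3^2$ in two ways.

\subsection{The determinants in terms of the spectrum}

\begin{lemma}\label{L-poly}
The function $\cE_{ab}$ is a polynomial of degree at most $(|a|+|b|)/2$.
\end{lemma}

\begin{proof}
\textbf{(A)} \emph{Bounds on $\chi$.} For the round metric, $\chi$ is equal to $\chi_0(\lambda)=-\frac1\pi\cos\big(\pi\sqrt{\lambda+1/4}\big)$. By Theorem~\ref{T-Z},
\[
|\chi(\lambda)|\le C\,|\chi_0(\lambda)|\exp\Big(C\sum_{k\ge1}\frac1{|\Lambda_k-\lambda|}\Big).
\]
The sum is bounded on the imaginary axis, and it is uniformly bounded on the circles $|\lambda-\Lambda_k|=k$, on which $\chi_0$ is bounded as well. Using Cauchy's inequality on these circles, we obtain
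\begin{equation}\label{E-chi}
|\chi(\lambda)|\le Ce^{\pi|\Imm\sqrt\lambda|}\ \text{ for } \lambda\in i\R,\qquad|\chi'(\mu_k)|\le\frac Ck\ \text{ for } k\ge1 .
\end{equation}

\smallskip\noindent\textbf{(B)} \emph{The order of $\cE_{ab}$.} With products meaning composition,
\[
G_\lambda=\sum_{j<n}(\lambda+1)^j\,G_{-1}^{\,j+1}+(\lambda+1)^n\,G_{-1}^{\,n}G_\lambda .
\]
For large $n$, the kernel of the last term is of class $C^4$, with a norm which grows polynomially in $\lambda$ as long as $\lambda$ stays at distance at least $1$ from the spectrum. Hence $\cG_{ab}$ is polynomially bounded on the circles $|\lambda|=k^2$, for large $k$. Since $\chi$ has order $\frac12$, the function $\cE_{ab}$ has order at most $\frac12$.

\smallskip\noindent\textbf{(C)} \emph{Finite propagation speed.} Let $\lambda=\nu^2$, with $\Imm\nu\ge1$. Then
\[
(-\Delta_g-\lambda)^{-1}=\frac i\nu\int_0^\infty e^{i\nu t}\cos\big(t\sqrt{-\Delta_g}\big)\,dt .
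\]
Let $\varphi$ be a smooth function, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The kernel of $\cos(t\sqrt{-\Delta_g})$ vanishes where the distance exceeds $t$. Inserting the factor $\varphi(|\nu|(t-\pi))$ in the integral therefore does not change the kernel near $(x,y)$. The new operator is $\Phi(\sqrt{-\Delta_g})$, and integrations by parts show that, for all $n$ and $\tau\ge0$,
\[
|\Phi(\tau)|\le C_n\,|\nu|^n(1+\tau)^{-n}e^{-\pi\Imm\nu}.
\]
Summing the eigenfunction expansion with $n$ large, we find that $|\cG_{ab}(\lambda)|\le C|\nu|^ne^{-\pi\Imm\nu}$. By \eqref{E-chi}, the function $\cE_{ab}$ is polynomially bounded on the imaginary axis. Its order is less than $1$, so the Phragm\'en-Lindel\"of theorem, applied in the two half-planes, shows that it is a polynomial.

\smallskip\noindent\textbf{(D)} \emph{The degree.} By H\"ormander's estimate \cite{Hor} and elliptic regularity, a $\mu_k$-eigenfunction satisfies $\|u\|_{C^m}\le Ck^{m+1/2}\|u\|_{L^2}$. Hence $|(J_a\otimes J'_b)\Pi_k^g|\le Ck^{1+|a|+|b|}$. By \eqref{E-res} and \eqref{E-chi}, $|\cE_{ab}(\mu_k)|\le C\mu_k^{(|a|+|b|)/2}$ for all $k\ge1$, and the bound on the degree follows.
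\end{proof}

By Lemma~\ref{L-poly}, the functions $\chi^2D_2$, $\chi^3D_3$ and $\chi^4D_4$ are polynomials of degrees at most $1$, $2$ and $4$. By \eqref{E-res}, the matrix $(\cE_{ab}(\mu_k))$ has rank at most $2k+1$. The polynomial $\chi^nD_n$ therefore vanishes at $\mu_k$ to order at least $n-(2k+1)$. This accounts for all the zeros, and there are constants $c_2,c_3,c_4$ such that
\begin{equation}\label{E-D}
\chi^2D_2=c_2\,\lambda,\qquad\chi^3D_3=c_3\,\lambda^2,\qquad\chi^4D_4=c_4\,\lambda^3\Big(1-\frac\lambda{\mu_1}\Big).
\end{equation}

\subsection{The determinants near $\lambda=0$}

\begin{lemma}\label{L-zero}
None of the $D_n$ vanishes identically and, as $\lambda\to0$,
\[
\frac{D_2D_4}{D_3^2}=\frac12\Big(1-\frac\lambda2+O(\lambda^2)\Big).
\]
\end{lemma}

\begin{proof}
Let $G$ be the Green function with mean value zero. Then
\[
G_\lambda=-\frac1{4\pi\lambda}+G+\lambda\,G^2+O(\lambda^2).
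\]
By conformal invariance, there are functions $\phi$ and $\phi'$, smooth away from $y$ and $x$ respectively, such that
\[
G(q,q')=-\frac1{2\pi}\log|1-z(q)\zeta(q')|+\phi(q)+\phi'(q').
\]
For $a\ne0$, let $\gamma_a:=J_a\phi$ and $\gamma_a':=J'_a\phi'$. Expanding the logarithm, we obtain, for $a,b\ne0$,
\[
(J_a\otimes J'_b)\,G=\frac{\delta_{ab}}{4\pi|a|},\qquad(J_a\otimes J'_0)\,G=\gamma_a,\qquad(J_0\otimes J'_b)\,G=\gamma'_b ,
\]
where $\delta_{ab}$ is the Kronecker symbol.

Let $\xi_a$ be the distribution obtained by applying $J_a$ to the first variable of $G$, and $\xi_a'$ the one obtained by applying $J'_a$ to the second variable. Both have integral zero. For $a=1,2$,
\[
\xi_a=\frac{z^{-a}}{4\pi a}+\gamma_a,\qquad\xi'_a=\frac{z^{a}}{4\pi a}+\gamma'_a ,
\]
with principal values at $x$ and $y$ when $a=2$. The case $a<0$ is obtained by complex conjugation. The singular supports of $\xi_a$ and $\xi_a'$ are disjoint, and $(\xi_a-\gamma_a)(\xi_a'-\gamma_a')$ is the constant $(4\pi a)^{-2}$. Integrating over the sphere, whose area is $4\pi$, we find that
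\[
(J_a\otimes J'_a)\,G^2+4\pi\gamma_a\gamma'_a=\frac1{4\pi a^2}.
\]
Consider now the Schur complement $\cS_{ab}:=\cG_{ab}-\cG_{a0}\,\cG_{0b}/\cG_{00}$, for $a,b\ne0$. Since $1/\cG_{00}=-4\pi\lambda+O(\lambda^2)$, the above formulas give
\[
\cS_{aa}=\frac1{4\pi|a|}\Big(1+\frac\lambda{|a|}\Big)+O(\lambda^2),\qquad\cS_{ab}=O(\lambda)\ \text{ for } a\ne b .
\]
Hence $D_n=\cG_{00}\big(\prod_{a\ne0}\cS_{aa}+O(\lambda^2)\big)$, the product being taken over the indices which define $D_n$. It follows that $D_2D_4/D_3^2=\cS_{22}/\cS_{-1,-1}+O(\lambda^2)$, which proves the lemma.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T-diam}]
By Lemma~\ref{L-zero}, the constants in \eqref{E-D} are not zero, and $D_2D_4/D_3^2$ is a nonzero multiple of $1-\lambda/\mu_1$. Comparing with the expansion in the same lemma, we obtain $\mu_1=2$. We conclude by Theorem~\ref{T-H}.
\end{proof}

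\begin{proof}[Proof of Corollary~\ref{C-inv}]
Rescale the area to $4\pi$. A power of the isometry is an orientation preserving involution $\sigma\ne\mathrm{Id}$. Being a M\"obius transformation, $\sigma$ has two fixed points $x$ and $y$, at which its differential is $-\mathrm{Id}$. Let $d$ be their distance, and let $\gamma$ be a unit speed geodesic with $\gamma(0)=x$ and $\gamma(d)=y$. Then $\gamma(-t)=\sigma(\gamma(t))$ for all $t$. It follows that $\gamma(-d)=\gamma(d)$ and $\gamma'(-d)=\gamma'(d)$, so that $2d$ is a period of $\gamma$. By Theorem~\ref{T-Z}, $d\ge\pi$, and Theorem~\ref{T-diam} applies.
\end{proof}

\section{Further Remarks}\label{S-final}

\begin{remark}
Suppose that there is a metric of area $4\pi$, with round multiplicities and nonconstant curvature. It must be a Zoll metric of diameter less than $\pi$, with no orientation preserving isometry of even order, and its isometry class must stay away from a fixed neighborhood of $g_0$. We do not know how to rule out such a metric.
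\end{remark}

\begin{remark}
The two proofs have a common geometric content. To first order, $\frac12\psi(\theta)$ is the change in the length of the meridian of longitude $\theta$, so that $\psi$ measures how the geodesics issued from a point fail to refocus at time $\pi$. Estimate~\eqref{E-key} says that, for round multiplicities, the third Fourier coefficient of this defect has essentially the same modulus at every point of the sphere. The topology of the sphere then forces it to vanish. In Section~\ref{S-diam}, the defect is zero at one point by assumption, and this replaces the topological argument. A nonperturbative form of \eqref{E-key} would be a natural way to attack the remaining case.
\end{remark}

\end{document}
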